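\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bdry}{\partial}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Sign}{Sign}

\begin{document}
\baselineskip 14pt

\title{A note on the concordance of graph knots and cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every topologically slice knot of zero simplicial volume is ribbon. Hence algebraic knots are linearly independent in the concordance group, and tight fibered knots of zero simplicial volume are concordant only when isotopic.
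\end{abstract}
\maketitle

In 1976 Rudolph asked if there are any linear relations in the concordance group among the algebraic knots, the links of irreducible plane curve singularities \cite{rudolph}. These knots are {\em tight fibered}: they are fibered and their open books support the tight contact structure on $S^3$. Baker proposed that this property alone rules out relations.

\begin{conjecture}[Baker \cite{baker}]\label{conj:baker}
Concordant tight fibered knots in $S^3$ are isotopic.
\end{conjecture}

He proved that tight fibered knots $K_0$ and $K_1$ are isotopic whenever $K_0\#-K_1$ is {\em ribbon} \cite[Theorem~3]{baker}. We remove the ribbon hypothesis for graph knots, and we do so in the locally flat category. In fact we classify all graph knots up to concordance and prove the Slice-Ribbon Conjecture for them (Theorem~\ref{thm:graph} and Corollary~\ref{cor:ribbon}). This answers Rudolph's question in full (Corollary~\ref{cor:rudolph}). For cables of arbitrary knots we obtain a weaker conclusion (Theorem~\ref{thm:cables}). Conjecture~\ref{conj:baker} itself remains open when the knot exteriors have hyperbolic pieces.

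Throughout, slice disks and concordances are only assumed to be locally flat, so our obstructions also hold smoothly. A knot is {\em rationally slice} if it bounds a locally flat disk in a topological rational homology $4$--ball. We write $-K$ for the reversed mirror image of $K$, and $J_{p,q}$ for the cable of $J$ with winding number $p\geq 2$ and $\gcd(p,q)=1$. The {\em graph knots} are those built from the unknot by cabling and connected sum. They are exactly the knots of zero simplicial volume \cite[Corollary~4.2]{gordon}. Algebraic knots are iterated torus knots with positive parameters, so they are graph knots.

Litherland showed that the positive torus knots are independent \cite{litherland}, but Livingston--Melvin found algebraically slice combinations of algebraic knots \cite{LM}. Hedden--Kirk--Livingston proved that certain of these are not slice \cite{HKL}; see also Zhang \cite{zhang}. The broadest earlier result we know is that of Conway--Kim--Politarczyk \cite{CKP}: for a fixed prime power $p$, the positive iterated torus knots $T_{p,q_1;\dots;p,q_r}$ with $q_r$ a prime not dividing $q_1\cdots q_{r-1}$ are independent. Ribbon obstructions go much further. Miyazaki showed that no nontrivial combination of iterated torus knots is ribbon \cite{miyazaki}, and Baker's theorem has been extended by Abe--Tagami \cite{AT}, Hom--Park \cite{HP}, and Agol--Ren \cite{AR}. These results bear on concordance only if one assumes the Slice-Ribbon Conjecture.

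\medskip
Our starting point is that the exterior of a slice disk has no second homology, so its metabelian representations lift to Heisenberg groups. These lifts detect the longitudes of companion knots. A power of the monodromy of a graph knot is a product of Dehn twists about such longitudes, and the twists must cancel if signature defects are to stay bounded. Bounding signatures by means of prime power covers is the method of Casson--Gordon \cite{CG2}. Cha used towers of such covers in concordance \cite{cha}, and Cochran--Harvey--Horn studied the signature defects of Dehn twists \cite{CHH}.

Fix a rationally slice knot $K$, and let $W$ be the exterior of a disk that it bounds \cite[\S9.3]{FQ}. Then $M=\bdry W$ is the $0$--surgery on $K$, and $W$ is a rational homology circle. Choose the epimorphism $\epsilon\colon\pi_1W\to\Z$ so that $d=\epsilon(\mu_K)$ is positive. For a disk in $B^4$ we have $d=1$. Let $\widetilde W$ be the corresponding infinite cyclic cover, with boundary $\widetilde M$ and deck transformation $t$, and put $W_k=\widetilde W/\langle t^k\rangle$. Let $\F$ be $\Q$, or $\F_\ell$ for a large prime $\ell$. Since $W$ is an $\F$--homology circle, the Wang sequence shows that $t-1$ is invertible on $H_i(\widetilde W;\F)$ for $i>0$. In particular these spaces are finite dimensional. Put $E=H_1(\widetilde W;\Q)$. We identify $\bigwedge^2E$ with the space of skew forms on $H^1(\widetilde W;\Q)$.

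We use Milnor's duality theorem \cite{milnor}, which holds for topological manifolds \cite{kawauchi}. If an infinite cyclic cover of a compact oriented $n$--manifold has finite dimensional rational homology, then it satisfies rational Poincar\'e--Lefschetz duality in dimension $n-1$. The fundamental class is that of a compact hypersurface separating the ends. Thus the cup product gives a nondegenerate $t$--invariant skew form on $H^1(\widetilde M;\Q)$, the {\em Milnor form}, and the image $U$ of $H^1(\widetilde W;\Q)$ is a $t$--invariant Lagrangian.

\begin{lemma}\label{lem:blocks}
Let $H^1(\widetilde M;\Q)=\bigoplus_{v\in V}H_v$ be a $t$--invariant orthogonal decomposition, and let $\Theta_v\in\bigwedge^2E$ be the pullback of the form on $H_v$. Then $V$ has a partition into {\em blocks} such that, for $f\colon V\to\Q$, we have $\sum f(v)\Theta_v=0$ if and only if $f$ is constant on every block. For each block $B$, the space $\bigoplus_{v\in B}H_v$ has a $t$--invariant Lagrangian.
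\end{lemma}

\begin{proof}
Let $f$ act on $H_v$ as the scalar $f(v)$. Then $\sum f(v)\Theta_v=0$ says that $fU\subset U^\perp=U$. The functions with this property form a unital subalgebra of $\Q^V$, and any such subalgebra consists of the functions constant on the blocks of some partition. Now $U$ is the direct sum of the invariant isotropic subspaces $\one_BU$. By dimension, each is a Lagrangian in its summand.
\end{proof}

By a {\em companion} we mean a knot $C$ with an orientation preserving embedding of its exterior $X_C$ in $M$ such that the {\em level} $w_C=\epsilon(\mu_C)$ is positive. The preimage of $X_C$ in $\widetilde M$ consists of $w_C$ copies of its infinite cyclic cover. Lift a Seifert surface of $C$ to one of them, and choose a symplectic basis $\gamma_i,\delta_i$ for its homology. In $\bigwedge^2E$ put
\[
\omega_C=\sum_i\gamma_i\wedge\delta_i,\qquad \Omega_C=\sum_{r=0}^{w_C-1}t^r\omega_C,\qquad x_C=\Omega_C/w_C .
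\]
Here $\omega_C$ is the pullback of the Milnor form of that one copy, so $t^{w_C}\omega_C=\omega_C$. Hence $\Omega_C$ is $t$--invariant.

\begin{lemma}\label{lem:heis}
Take finitely many companions $C$ and a linear functional $\beta\colon\bigwedge^2E\to\Q$, and put $b_C=\beta(x_C)$. For every sufficiently large prime $\ell$ there are a finite $\ell$--group $P$, a group $\Gamma=P\rtimes\langle s\rangle$ with $\langle s\rangle\cong\Z$, an element $z\in P$ of order $\ell$ that is central in $\Gamma$, and a homomorphism $\rho\colon\pi_1W_\ell\to\Gamma$ covering $\epsilon/\ell$, with these properties.
\begin{enumerate}
\item Every lift of the longitude $\lambda_C$ to $W_\ell$ is sent to $z^{b_C}$, where $b_C$ is read modulo $\ell$.
\item The group $\bar E=P/\langle z\rangle$ is abelian, and $s$ fixes only its identity.
\item The principal $\Gamma$--cover $\widehat W\to W_\ell$ given by $\rho$ has finite dimensional rational homology.
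\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=t_{\rm ss}t_{\rm u}$ be the Jordan decomposition on $E$. Each $t^r\omega_C$ is fixed by a power of $t$, and hence by $t_{\rm u}$. So $t_{\rm ss}$ agrees with $t$ on these vectors and fixes $x_C$. Compose $\beta$ with the $t_{\rm ss}$--equivariant projection onto the fixed space of $t_{\rm ss}$ in $\bigwedge^2E$. This leaves $b_C$ unchanged and makes $\beta$ invariant under $t_{\rm ss}$. Now $\beta(t^r\omega_C)=b_C$ for all $r$.

Identify $E$ with $\Q^n$. Since $H_1(\widetilde W;\Z)$ is finitely generated over $\Z[t^{\pm1}]$, we may choose $D$ so that its image lies in $\Z[1/D]^n$ and so that $t_{\rm ss}^{\pm1}$, $t_{\rm u}^{\pm1}$, $(t-1)^{-1}$ and $\beta$ are defined over $\Z[1/D]$. For $\ell>\max(2,n,D)$, reduction modulo $\ell$ gives an equivariant homomorphism $\pi_1\widetilde W\to\bar E=\F_\ell^n$. On $\bar E$ we have $t_{\rm u}^\ell=1$, so $t^\ell$ preserves $\beta$. Let $P=\bar E\times\F_\ell$ with the product
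\[
(e,a)(e',a')=\bigl(e+e',\,a+a'+\tfrac12\beta(e\wedge e')\bigr).
\]
Put $z=(0,1)$ and let $s$ act by $(e,a)\mapsto(t^\ell e,a)$. Since $t^\ell-1=(t-1)^\ell$ in characteristic $\ell$, (2) holds.

The map $\pi_1\widetilde W\to\bar E$ extends to $\pi_1W_\ell\to\bar E\rtimes\langle s\rangle=\Gamma/\langle z\rangle$. The obstruction to lifting this to $\Gamma$ lies in $H^2(\pi_1W_\ell;\F_\ell)$, which injects into $H^2(W_\ell;\F_\ell)$. The latter vanishes by the Wang sequence, because $t^\ell-1$ is invertible on $H_i(\widetilde W;\F_\ell)$ for $i=1,2$. So a lift $\rho$ exists. A lift of $\lambda_C$ bounds a lift of the Seifert surface, so it is a product of commutators of the corresponding basis curves. As $[(e,a),(e',a')]=z^{\beta(e\wedge e')}$, its image is $z^{\beta(t^r\omega_C)}$ for some $r$. This gives (1).

For (3) we follow \cite{CG2}. The space $\widehat W$ is a principal $P$--cover of $\widetilde W$, and the module $\F_\ell[P]$ has a composition series with trivial factors. Hence $H_*(\widehat W;\F_\ell)$ is finite dimensional. Up to homotopy, the chain complex of $\widehat W$ is a finite free complex over $\Z[s^{\pm1}]$. It is acyclic over $\F_\ell(s)$. Ranks of matrices cannot rise on reduction modulo $\ell$, so it is also acyclic over $\Q(s)$.
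\end{proof}

For a closed oriented $3$--manifold $Y$ and $\chi\colon H_1(Y)\to\Z/\ell$, let $\sigma(Y,\chi)$ be the Casson--Gordon invariant \cite{CG1}. Whenever $\chi$ extends over a compact oriented $4$--manifold $X$ with $\bdry X=Y$, this is the difference of the $\chi$--twisted and ordinary signatures of $X$. Here $X$ may be topological \cite[\S14B]{wall}. Write $\psi(y)=\{y\}(1-\{y\})$, where $\{y\}$ is the fractional part. If $N$ is the circle bundle of Euler number $m$ over a torus and $c$ is its fiber, then
\begin{equation}\label{eq:nil}
\bigl|\sigma(N,\chi)\mp 2m\,\psi(\chi(c)/\ell)\bigr|\leq 2,
\end{equation}
with a sign that depends only on conventions. Indeed, if $\chi(c)=0$ then $\chi$ extends over the disk bundle. Otherwise the cover extends over the disk bundle with branching along the zero section, and \eqref{eq:nil} follows from the branched cover formula of \cite{CG1}.

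\begin{lemma}\label{lem:twist}
Fix a prime $\ell$ and disjoint simple closed curves $c_1,\dots,c_n$ in a closed oriented surface $\Sigma$, possibly disconnected. For $m_i\in\ell\Z$, let $Y$ be the mapping torus of the product of the $m_i$--th powers of the Dehn twists about the $c_i$. Then, with a universal sign,
\[
\sigma(Y,\chi)\mp2\sum_im_i\,\psi(\chi(c_i)/\ell)
\]
is bounded independently of the $m_i$ and of $\chi\colon H_1(Y)\to\Z/\ell$.
\end{lemma}

\begin{proof}
The annulus supporting the $i$th twist sweeps out a submanifold of $Y$ bounded by two copies of $c_i\times S^1$. For each $i$, attach $T^2\times I\times I$ to $Y\times I$ along collars of these two tori. This gives a cobordism $Z$ from $Y$ to $(\Sigma\times S^1)\sqcup N_1\sqcup\dots\sqcup N_n$. Here $N_i$ is the mapping torus of the $m_i$--th power of a Dehn twist of a torus. So it is a circle bundle over a torus with fiber $c_i$ and, up to a universal sign, Euler number $m_i$.

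The $S^1$ factors of the two tori differ in $H_1(Y)$ by $\pm m_ic_i$, so $\chi$ extends over $Z$. Up to homotopy, $Z$ is a complex whose number of cells does not depend on the $m_i$. Its twisted and ordinary signatures are therefore bounded. Since $\Sigma\times S^1$ has only finitely many characters to $\Z/\ell$, the lemma follows from \eqref{eq:nil}.
\end{proof}

\medskip
We describe a graph knot by a finite rooted forest in which each vertex $v$ carries coprime integers $(p_v,q_v)$ with $p_v\geq2$. Recursively, $J_v$ is the connected sum of the knots $K_u$ over the children $u$ of $v$, and $K_v=(J_v)_{p_v,q_v}$. The knot of the forest is the sum of the $K_v$ over the roots, and an empty sum is the unknot. A leaf describes a torus knot. By deleting trivial leaves and using the symmetry of torus knots, we always arrange that $|q_v|>p_v$ at each leaf.

The {\em mirror} of the tree at $v$ is obtained by negating every $q$; it describes $-K_v$. We count the roots as siblings of one another. A forest is {\em reduced} if the trees at two siblings are never mirrors of each other.

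Suppose our rationally slice knot $K$ is given by a forest. From here through Theorem~\ref{thm:graph}, the companions are the $K_v$ and the $J_v$, regarded as distinct even when their boundary tori are parallel. Write $w_v$ for the level of $K_v$, and call it the level of $v$. Roots have level $d$, while $J_v$ and the children of $v$ have level $p_vw_v$. Define the {\em weights}
\[
\kappa_{K_v}=\frac1{p_vq_v},\qquad \kappa_{J_v}=-\frac{p_v}{q_v}.
\]

The tori $\bdry X_C$ cut $M$ into Seifert fibered pieces. Each $v$ contributes a cable space, whose fiber is $p_vq_v\mu+\lambda$ on $\bdry X_{K_v}$ and $q_v\mu+p_v\lambda$ on $\bdry X_{J_v}$. Every other piece is the product of a planar surface with a meridian. As $\epsilon$ is nonzero on all Seifert fibers, it is represented by a fibration $M\to S^1$ transverse to them. Its fiber $F$ meets $\bdry X_C$ in $w_C$ copies of $\lambda_C$.

Flow along the Seifert fibers at unit speed over $S^1$, interpolating linearly across collars of the tori. On crossing the collar of $\bdry X_C$ inwards, the velocity changes by $(\kappa_C/w_C)\lambda_C$. So when $k$ is sufficiently divisible, the $k$th power of the monodromy is a product of Dehn twists, with exponent $k\kappa_C/w_C$ about each of the $w_C$ copies of $\lambda_C$. The handedness convention is the same for all $C$. This description is classical; compare \cite[\S13]{EN}.

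\begin{lemma}\label{lem:balance}
For every nonzero $x\in\bigwedge^2E$, the weights of the companions $C$ with $x_C=\pm x$ sum to zero.
\end{lemma}

\begin{proof}
Choose $\beta$ so that $\beta(x)$ and all $b_C=\beta(x_C)$ are integers, $\beta(x)\neq0$, and $b_C=\pm\beta(x)$ only if $x_C=\pm x$. Apply Lemma~\ref{lem:heis} with a large prime $\ell$. Let $k$ run through the multiples of a sufficiently divisible integer $k_0$, so that in particular $s^{k/\ell}$ is central. Consider the $\Z/\ell$--cover of compact manifolds
\[
\widehat W/\langle s^{k/\ell}\rangle\longrightarrow X_k=\widehat W/\langle s^{k/\ell},z\rangle,
\]
and let $\chi$ be its character. By Lemma~\ref{lem:heis}(3) and the Wang sequence, the Betti numbers of the covering manifold are bounded independently of $k$. Hence $\sigma(\bdry X_k,j\chi)$ is bounded in $k$ for each integer $j$.

The manifold $\bdry X_k$ fibers over the circle, and its fiber is a fixed $|\bar E|$--sheeted cover $\Sigma\to F$. By Lemma~\ref{lem:heis}(1), each copy of $\lambda_C$ in $F$ has $|\bar E|$ lifts to $\Sigma$, and $\chi$ takes the value $b_C$ on all of them. For $k=k_0$ the monodromy is the lifted product of twists, composed with a covering automorphism of $\Sigma\to F$. That automorphism has finite order and commutes with the product, so we remove it by enlarging $k_0$. We may also assume that $\ell$ divides all the exponents. Lemma~\ref{lem:twist} now shows that
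\[
2k\,|\bar E|\sum_C\kappa_C\,\psi(jb_C/\ell)
\]
is bounded in $k$. So the sum vanishes.

This holds for all $j$ and all large $\ell$. By continuity, $\sum_C\kappa_C\,\psi(b_Cy)=0$ for all real $y$. Now $\psi$ is even and $\psi(0)=0$. Moreover the functions $\psi(by)$ for $b=1,2,\dots$ are linearly independent, since in a relation the term with largest $b$ would be the only one with a corner at $y=1/b$. The coefficient of $\psi(|\beta(x)|y)$ is the sum in the statement.
\end{proof}

\begin{theorem}\label{thm:graph}
The knot of a nonempty reduced forest is not rationally slice.
\end{theorem}

\begin{proof}
Suppose that it is. Call $v$ {\em essential} if $|q_v|\geq2$; all leaves are essential. The curves $F\cap\bdry X_C$ are nullhomologous in $F$. The surface $F$ meets the product pieces in planar surfaces, and it meets the cable space of $v$ in $w_v$ punctured copies of the fiber of $T_{p_v,q_v}$. So $H^1(\widetilde M;\Q)=H^1(F;\Q)$ is an invariant orthogonal sum of spaces $H_v$, one for each essential $v$. The signature function of $H_v$ is $\zeta\mapsto\sigma_{T_{p_v,q_v}}(\zeta^{w_v})$, as in \cite{litherland}.

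Apply Lemma~\ref{lem:blocks}. The signature functions sum to zero over each block, away from their jumps. Those of the nontrivial positive torus knots are linearly independent \cite{litherland}, so no block is a singleton. Let $S(C)$ be the set of essential vertices whose cable spaces lie in $X_C$. Then $\Omega_C=\sum_{v\in S(C)}\Theta_v$, which vanishes exactly when $S(C)$ is a union of blocks. Vertices in $X_C$ have level at least $w_C$. We often use the following fact.
\begin{itemize}
\item[$(*)$] Distinct companions of equal level have disjoint exteriors, except that $X_{K_u}\subset X_{J_v}$ when $u$ is a child of $v$.
\end{itemize}

\smallskip
{\em Step 1. Suppose $x_C\neq0$. Then every $C'$ with $x_{C'}=\pm x_C$ has level $w_C$. Moreover there is a $C'$ of level $w_C$, disjoint from $C$, such that $S(C)\cup S(C')$ is a union of blocks.}

Choose a block $B$ that meets both $S(C)$ and its complement. If $x_{C'}=\pm x_C$, then $\one_{S(C)}/w_C\mp\one_{S(C')}/w_{C'}$ is constant on $B$. This forces $w_{C'}=w_C$. It also forces $S(C')\cap B$ to equal $S(C)\cap B$ if $x_{C'}=x_C$, and to equal $B-S(C)$ if $x_{C'}=-x_C$.

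So the companions with $x_{C'}=x_C$ overlap pairwise. By $(*)$ there is just one of them, or there are two, of the form $K_u$ and $J_v$. In either case their total weight is nonzero, since $p_v/q_v$ is in lowest terms and $p_v\geq2$. By Lemma~\ref{lem:balance}, some $C'$ has $x_{C'}=-x_C$. Neither of $S(C)$ and $S(C')$ contains the other, so $C$ and $C'$ are disjoint. Since $\Omega_C+\Omega_{C'}=0$, the set $S(C)\cup S(C')$ is a union of blocks.

\smallskip
{\em Step 2. Every block is a pair $\{v,\bar v\}$ with $w_{\bar v}=w_v$ and $T_{p_{\bar v},q_{\bar v}}=-T_{p_v,q_v}$.}

Let $v$ have the greatest level in a block $B$. Then $S(K_v)\cap B=\{v\}$. By Step 1, $B-\{v\}$ lies in a companion $C'$ of level $w_v$ that does not contain $v$. So all members of $B$ have the same level, and the argument applies to each $v\in B$. The vertices of level $w_{C'}$ in $C'$ are the single vertex $a$ if $C'=K_a$, and the children of $a$ if $C'=J_a$. If $|B|\geq3$, it follows for each $v\in B$ that the other members are siblings of one another but not of $v$. This is absurd. So $|B|=2$, and the independence of the signature functions gives the last assertion.

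\smallskip
Call $\bar v$ the conjugate of $v$, and note that $\Theta_{\bar v}=-\Theta_v$. Say that distinct vertices $v$ and $v^*$ are {\em mates} if they have the same level, their trees are mirrors, and $S(K_{v^*})=\overline{S(K_v)}$. As $S(K_v)$ is never empty, $(*)$ shows that a vertex has at most one mate. Mates satisfy $x_{K_{v^*}}=-x_{K_v}$ and $\kappa_{K_{v^*}}=-\kappa_{K_v}$. Since the forest is reduced, mates are never siblings.

\smallskip
{\em Step 3. Every vertex has a mate.}

We induct downwards on the level. Assume that all vertices of level greater than $w$ have mates. If $a$ has children of level greater than $w$, then their mates lie outside $J_a$. So $S(J_a)$ is nonempty and disjoint from its conjugate, and $x_{J_a}\neq0$.

First let $v$ be a vertex of level $w$ that is not a leaf, and apply Lemma~\ref{lem:balance} to $x_{J_v}$. By Step 1, all companions in the sum have level $p_vw>w$. Those of the form $K_u$ therefore cancel in pairs of mates. Hence there is a vertex $v^*\neq v$ with $x_{J_{v^*}}=\pm x_{J_v}$. For any such $v^*$, the sets $S(J_v)$ and $S(J_{v^*})$ are disjoint, and each is disjoint from its own conjugate. Since $\one_{S(J_v)}\mp\one_{S(J_{v^*})}$ is invariant under conjugation, we get $S(J_{v^*})=\overline{S(J_v)}$. By $(*)$ this determines $v^*$. So the lemma reads
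\[
\frac{p_v}{q_v}+\frac{p_{v^*}}{q_{v^*}}=0 .
\]
Thus $(p_{v^*},q_{v^*})=(p_v,-q_v)$, and $v^*$ has level $w$, and $v^{**}=v$. By $(*)$, the children of $v^*$ are the mates of the children of $v$. So the trees at $v$ and $v^*$ are mirrors. If $v$ is not essential, then $v^*$ is its mate.

If $v$ is essential, we must also show that $\bar v=v^*$. Suppose not. The set $\overline{S(K_v)}=\{\bar v\}\cup S(J_{v^*})$ is disjoint from $S(K_v)$. So it lies in the companion $C'$ that Step 1 provides for $K_v$. By $(*)$, $C'$ contains $v^*$ as well as $\bar v$. Hence $C'=J_a$, where $\bar v$ and $v^*$ are children of $a$ and $v$ is not. The conjugate $\overline{v^*}$ lies in $S(K_v)\cup S(C')$, has level $w$, and differs from $v$. So it too is a child of $a$. But the same reasoning, with $v$ and $v^*$ exchanged, shows that $\overline{v^*}$ and $v$ are siblings. This contradiction shows that $v^*$ is the mate of $v$.

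We have just seen that conjugation preserves the essential vertices of level $w$ that are not leaves. So if $v$ is a leaf of level $w$, then $\bar v$ is also a leaf. By Step 2 and our normalization of leaves, $\bar v$ is the mate of $v$. This completes the induction.

\smallskip
The roots are exactly the vertices of level $d$. So the mate of a root is a root, and hence a sibling. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:ribbon}
Every graph knot is ribbon concordant to the knot of a reduced forest, and non-isomorphic reduced forests give non-concordant knots. A graph knot that is slice, or merely rationally slice, is ribbon.
\end{corollary}

\begin{proof}
Two siblings with mirror trees contribute a summand $L\#-L$, which is ribbon. Cabling and connected sum preserve ribbon concordance. So deleting both trees and renormalizing the leaves changes the knot by a ribbon concordance. Repeating this, we reach a reduced forest. If the knot is rationally slice, this forest is empty by Theorem~\ref{thm:graph}, and the knot is ribbon.

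Given two reduced forests with concordant knots, take the union of the first with the mirror of the second. Delete pairs of roots with mirror trees until none remain. Each pair has one root from each forest. The result is reduced, hence empty, so the two forests are isomorphic.
\end{proof}

\begin{corollary}\label{cor:rudolph}
Any set of nontrivial iterated torus knots, no two of which are mirror images, is linearly independent in the topological concordance group. In particular the nontrivial algebraic knots are linearly independent, both topologically and smoothly.
\end{corollary}

\begin{proof}
These knots are given by trees that are paths. No tree is its own mirror, so a nontrivial linear combination is given by a nonempty reduced forest. For algebraic knots every $q_v$ is positive, so no two of the paths are mirrors.
\end{proof}

Combining Corollary~\ref{cor:ribbon} with \cite[Theorem~3]{baker} gives the promised case of the conjecture.

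\begin{corollary}\label{cor:baker}
Let $K_0$ and $K_1$ be tight fibered graph knots. If $K_0\#-K_1$ is rationally slice, then $K_0=K_1$. In particular Conjecture~\ref{conj:baker} holds for graph knots in both categories. \qed
\end{corollary}

\medskip
When hyperbolic pieces are present, no power of the monodromy is a product of twists about disjoint curves. For cables we can still extract information, by using a deck transformation that moves every lift of the companion off itself.

\begin{theorem}\label{thm:cables}
Let $K_i=(J_i)_{p_i,q_i}$ for $i=1,\dots,m$, where the $J_i$ are arbitrary knots, and put $n_i=p_iq_i$. Suppose that $K_1\#\cdots\#K_m$ is slice. Then the summands that are not algebraically slice can be partitioned into pairs $K_i,K_j$ such that $K_i\#K_j$ is algebraically slice, and either $n_j=-n_i$ or $n_j=n_i=\pm2$.
\end{theorem}

\begin{proof}
Let $K$ be the sum, so that $d=1$. Apply Lemma~\ref{lem:blocks} to the splitting of $H^1(\widetilde M;\Q)$ given by the summands. Then $\Theta_i=\Omega_{K_i}=x_{K_i}$. A knot is algebraically slice exactly when its Milnor form has an invariant Lagrangian, so the sum of the knots in any block is algebraically slice. Put $A=\{i:\Theta_i\neq0\}$. For $i\notin A$ the set $\{i\}$ is a block. It therefore suffices to show that each $i\in A$ lies in a block $\{i,j\}$ with $1/n_i+1/n_j\in\Z$.

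Take any $\beta$ with $b_i=\beta(\Theta_i)\neq0$ for all $i\in A$. Rescale it so that each $a_i=1/b_i$, for $i\in A$, is an integer. We claim that
\begin{equation}\label{eq:cot}
\Phi(y)=\sum_{i\in A}\Bigl(\cot\pi\bigl(a_iy-\tfrac1{n_i}\bigr)-\cot\pi a_iy\Bigr)
\end{equation}
vanishes identically.

Let $g$ be an isometry of a real vector space with a nondegenerate skew form. Define $\Sign(g)=\sum_{|\zeta|=1}\zeta\,\sign(H_\zeta)$, where $H_\zeta$ is the generalized $\zeta$--eigenspace with the Hermitian form $\sqrt{-1}\,\langle u,\bar u'\rangle$. This is additive under invariant orthogonal sums. It is unchanged on passing to $L^\perp/L$ for an invariant isotropic subspace $L$, so it vanishes if there is an invariant Lagrangian. It also vanishes if $g$ cyclically permutes $r\geq2$ orthogonal summands, since $g$ is then unitarily conjugate to $e^{2\pi\sqrt{-1}/r}g$. Finally, suppose $g$ is a periodic, orientation preserving map of a closed surface, with isolated fixed points and rotation angles $2\pi\theta$ there. The $G$--signature theorem \cite{AS} then gives $\Sign(g)=\pm\sqrt{-1}\sum\cot\pi\theta$ on $H^1$, with a universal sign.

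Apply Lemma~\ref{lem:heis} to the companions $K_i$, with $\ell$ a large prime, and put $\widehat M=\bdry\widehat W$. We may replace $s$ by $\rho(\mu_K^\ell)$, since this has the same action on $\bar E$. By Lemma~\ref{lem:heis}(2), the elements $g=sz^h$ for $h\in\Z/\ell$ are pairwise non-conjugate. By Lemma~\ref{lem:heis}(3) and Milnor duality, $H^1(\widehat M;\R)$ has a $\Gamma$--invariant Lagrangian. So $\Sign(g)=0$ on this space.

Cut $M$ along the tori $\bdry X_{K_i}$ and $\bdry X_{J_i}$. The pieces are the $X_{J_i}$, the cable spaces $Q_i$, and the product $Q_0$ of a planar surface with the meridian. The tori lift to finitely many cylinders in $\widehat M$. Let $L\subset H^1(\widehat M;\R)$ be the image of $H^0$ of the cylinders under the Mayer--Vietoris coboundary. Pairing with $L$ evaluates a class on the cores of the cylinders. So $L^\perp$ consists of the classes that vanish on them, and $L\subset L^\perp$. Thus $L^\perp/L$ is the orthogonal sum of the spaces $\ker(H^1(\widehat X)\to H^1(\bdry\widehat X))$, over the components $\widehat X$ of the preimages of the pieces. Since $g$ covers $t^\ell$ and $p_i\nmid\ell$, it preserves no component over $X_{J_i}$ or over $\bdry X_{J_i}$. So the pieces $X_{J_i}$ contribute nothing to $\Sign(g)$.

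Over $Q_0,\dots,Q_m$ the Seifert fibers lift to lines. The space of these lines is a compact surface on which $g$ acts with finite order. Cap off its boundary circles with disks. The contribution of these pieces is then $\Sign(g)$ for the resulting closed surface. The fixed points of $g$ correspond to the lines and the boundary cylinders that it preserves.

A line can be preserved only if its Seifert fiber $c$ has $\epsilon(c)=\pm1$. Then $c$ is a fiber of $Q_0$, or it is the exceptional fiber of a $Q_i$ with $|q_i|=1$. In that case $g$ is conjugate to $\rho(c^{\pm\ell})$. So no line is preserved once we discard at most $m+1$ values of $h$, including $h=0$.

The cylinders over $\bdry X_{K_i}$ correspond to the cosets of $\langle s,z^{b_i}\rangle$ in $\Gamma$. If $i\notin A$, none is preserved, since $g$ is not conjugate to $s$. If $i\in A$, the cosets form a copy of $\bar E$, and exactly one is preserved by Lemma~\ref{lem:heis}(2). That cylinder is the plane with basis $\mu,\lambda$ modulo $\ell\lambda$, and $g$ translates it by $\ell\mu+ha_i\lambda$. On the side of $Q_0$ we collapse the direction $\mu$, so $g$ rotates the boundary circle by $ha_i/\ell$ of a turn. On the side of $Q_i$ we collapse the direction $n_i\mu+\lambda$, so $g$ rotates it by $ha_i/\ell-1/n_i$ of a turn. The two sides induce opposite orientations on the circle. Hence $\Phi(h/\ell)=0$ for all but $m+1$ values of $h$. But $\Phi$ is a rational function of $e^{2\pi\sqrt{-1}y}$ that does not depend on $\ell$. This proves the claim.

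Now fix $i\in A$. Choose $\beta$ so that $|b_j/n_j|>|b_i|$ for every $j\in A$ with $\Theta_j$ not proportional to $\Theta_i$. To do so, perturb a functional that vanishes on $\Theta_i$ and on none of those $\Theta_j$. The poles of the $j$th term of \eqref{eq:cot} form the set $b_j\Z\cup b_j(\Z+1/n_j)$. So the pole of the $i$th term at $b_i/n_i$ must be cancelled by a term $j\neq i$ with $\Theta_j=r\Theta_i$ for some $r\neq0$. Then $\one_{\{j\}}-r\one_{\{i\}}$ is constant on blocks. Since $\{i\}$ is not a block, $\{i,j\}$ is a block and $r=-1$. Finally $b_i/n_i\in-b_i(\Z+1/n_j)$, so $1/n_i+1/n_j\in\Z$.
\end{proof}

\begin{corollary}\label{cor:cables}
If $J_{p,q}$ and $J'_{p',q'}$ are concordant and not algebraically slice, with $q,q'>0$, then $pq=p'q'$. Any family of cables that are not algebraically slice, and whose values of $|pq|$ are distinct and greater than $2$, is linearly independent in the topological concordance group. \qed
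\end{corollary}

\begin{remark}
For odd $p\geq3$, the $(p,1)$--cables of the figure-eight knot have determinant $5$, so Corollary~\ref{cor:cables} applies to them. These knots are rationally slice, and Hom--Kang--Park--Stoffregen proved their independence in the smooth category \cite{HKPS}. Their topological independence answers a question of Lee \cite[Question~3]{lee}, who asked for a rationally slice knot of infinite topological order.

Hom--Park asked whether $J_{2,q}$ can be concordant to $T_{2,q}\#J_{2,-1}$ for a nontrivial L-space knot $J$ and $q<-1$ \cite{HP}. It cannot. The Alexander polynomial $\Delta_J(t^2)$ of $J_{2,-1}$ is nonconstant, with coefficients in $\{0,\pm1\}$ \cite{OS}. The middle coefficient of a nonconstant $f(t)f(t^{-1})$ is at least $2$. So $J_{2,-1}$ is not algebraically slice, and it has no possible partner in Theorem~\ref{thm:cables}.
\end{remark}

Theorem~\ref{thm:graph} requires every piece of the knot exterior to be Seifert fibered, and Theorem~\ref{thm:cables} requires every summand to be a cable. Neither constrains a hyperbolic summand. So we have not settled even the following case of Conjecture~\ref{conj:baker}.

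\begin{question}
Can a hyperbolic tight fibered knot be concordant to a torus knot?
\end{question}

\end{document}
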